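\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}

\allowdisplaybreaks[3]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Uniqueness and spectral gap for the Glauber dynamics in
continuum at high density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the Glauber dynamics in continuum for a class of smooth,
non-negative, positive definite pair potentials which contains the
Gaussian core model. At every temperature and all sufficiently large
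activities, the Gibbs measure is unique and exponentially mixing, and
the generator has a spectral gap. This proves the absence of a solid
phase at high density predicted by Stillinger. Above a fixed
temperature, uniqueness and the gap hold at all activities.
\end{abstract}

\section{Introduction}

In the Glauber dynamics in continuum, each particle dies at rate one.
New particles are born at a rate equal to the activity $z$ times the
Boltzmann factor of a pair potential $\phi$. The Gibbs measures of
$\phi$ are reversible for this process. Finkelshtein, Kondratiev,
Kutoviy and Zhizhina \cite{FKKZ} constructed the corresponding
non-equilibrium evolution for $\phi\geq0$ by a discretization of time,
and its ergodicity was studied in \cite{FKK}. Their hypotheses force
$zC_\phi\leq1/e$, where $C_\phi=\int(1-e^{-\phi})\,dx$. It is natural
to ask for which larger activities the dynamics still has a single
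equilibrium state and relaxes to it exponentially fast.

A spectral gap at low activity was obtained by Bertini, Cancrini and
Cesi \cite{BCC}, and for $zC_\phi<1$ by Kondratiev and Lytvynov
\cite{KL}. Michelen and Perkins \cite{MP} proved uniqueness of the
Gibbs measure for $zC_\phi<e$. Kondratiev, Kuna and Ohlerich
\cite{KKO} found a gap below a threshold determined by the negative
part of the Fourier transform of $1-e^{-\phi}$. Recently G\"obel,
Jenssen, Michelen, Pappik, Perkins and Schiller \cite{GJMPPS} deduced
uniqueness, analyticity and spatial mixing below the same threshold.
This threshold is infinite only if $1-e^{-\phi}$ is positive definite.
For all other potentials, these results stop at a finite activity.

A standard example is the Gaussian core model,
$\phi(x)=\beta e^{-|x|^2/2}$, whose threshold is finite at every
inverse temperature $\beta$. Stillinger \cite{St} predicted in 1976
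that this system freezes under compression at low temperature, and then
\emph{melts again} when it is compressed further. Liquid state theory
and simulations support this picture, and indicate that above a certain
temperature there is no freezing at any density \cite{LLWL,PSG}. Likos,
Lang, Watzlawek and L\"owen \cite{Likos} attributed this re-entrant
melting to the positivity of the Fourier transform of $\phi$ itself. To
our knowledge, neither the high-density fluid nor the maximal freezing
temperature had been established rigorously.

Here we prove both, in every dimension, for a class of potentials which
contains the Gaussian as well as potentials of finite range. For every
$\beta$ and all large $z$ there is exactly one Gibbs measure. It is
exponentially mixing, and its Glauber generator has a spectral gap
(Theorem~\ref{main}). For small $\beta$, uniqueness and the gap hold
for all $z>0$ (Corollary~\ref{cor}). In particular, finiteness of the
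threshold of \cite{KKO,GJMPPS} does not imply non-uniqueness at any
activity. We do not prove that a crystal exists at intermediate
densities. The convergence of the dynamics is obtained in $L^2$, not
from arbitrary initial states.

At high density the interaction is strong, but it is screened. We
center each finite-volume Gibbs measure at its mean-field density and
show that the remaining partition function is asymptotically Gaussian.
This step uses the sine-Gordon representation, as in the work on Debye
screening \cite{BF,Im,Ke}, but needs no cluster expansion. Decay for
the mean-field equation follows from the argument of Combes and Thomas
\cite{CT}. The result is a finite-size mixing estimate in the spirit of
Dobrushin and Shlosman \cite{DS}, which however requires one of the two
boundary conditions to be typical. To use it, we run a discrete time
chain which resamples large blocks, and couple two arbitrary copies of
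the chain with a third, stationary one. Path coupling \cite{BD} then
gives a contraction. The passage from block updates to the Glauber
generator follows the scheme of \cite{BCC}.

\section{Description of model}

\subsection{General facts and notations}

Let $d\geq1$, and let $\Gamma$ be the space of locally finite subsets
of $\R^d$. We identify a configuration with the sum of its Dirac
masses, and a density with the measure it defines. We write
$\langle f,\theta\rangle=\int f\,d\theta$ and
$\gamma_\Lambda=\gamma\cap\Lambda$, and $|\gamma|$ for the number of
points. For a bounded Borel set $\Lambda$, the space of configurations
in $\Lambda$ is $\Gamma_\Lambda$. It carries the Lebesgue--Poisson
measure $\lambda_z=\sum_kz^k(dx)^k/k!$ and the Poisson measures $\pi_n$
with intensities $n(x)\,dx$. A \emph{cylinder function} is a bounded
measurable function of $\gamma_\Lambda$ for some bounded $\Lambda$.

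For probability measures on $\Gamma_\Lambda$ we put
$\|P-P'\|=\sup_A|P(A)-P'(A)|$. The same distance between their
marginals on $\Gamma_V$, $V\subset\Lambda$, is denoted by
$\|P-P'\|_V$. We shall use two general facts.

\begin{lemma}\label{coupling}
There is a coupling $(\eta,\eta')$ of $P$ and $P'$ such that
\[
\Prob(\eta\neq\eta')=\|P-P'\|,\qquad
\Prob(\eta_V\neq\eta'_V)=\|P-P'\|_V.
\]
\end{lemma}
\begin{proof}
On the common part $P\wedge P'$ put $\eta=\eta'$. The marginals on
$\Gamma_V$ of the two remainders have the same difference as those of
$P$ and $P'$. Couple these marginals maximally, and complete the
configurations by the conditional laws of the remainders.
\end{proof}

\begin{lemma}[{cf.~\cite{Gao}}]\label{union}
For orthogonal projections $E_1,\ldots,E_m$ in a real Hilbert space,
\[
\|F\|^2-\|E_m\cdots E_1F\|^2\leq4\sum_i\|F-E_iF\|^2 .
\]
\end{lemma}
\begin{proof}
Put $F_0=F$, $F_i=E_iF_{i-1}$ and $Q_i=1-E_i$. The left-hand side
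equals $D=\sum_i\|Q_iF_{i-1}\|^2$. Moreover,
\[
D\leq2\langle F,F-F_m\rangle=2\sum_i\langle Q_iF,Q_iF_{i-1}\rangle
\leq2\Bigl(D\sum_i\|Q_iF\|^2\Bigr)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Glauber dynamics in continuum}

Let $\phi=\beta\Phi$, where $\beta>0$ and $\Phi:\R^d\to[0,\infty)$ is
smooth, even and not identically zero. We assume that, for all
multi-indices $\alpha$ and all $p\in\mathbb N$,
\begin{gather}
|\partial^\alpha\Phi(x)|\leq C_\alpha e^{-|x|},\qquad x\in\R^d,
\label{A1}\\
\int\Phi(x)\cosh(q\cdot x)\cos(k\cdot x)\,dx\geq-C_p|q|^p,\qquad
k\in\R^d,\ |q|\leq\tfrac12.\label{A2}
\end{gather}
For $q=0$, condition \eqref{A2} says that $\Phi$ is positive definite.
In particular, $\Phi(0)=\max\Phi>0$.

For $\Phi(x)=e^{-|x|^2/2}$ the integral in \eqref{A2} equals
$(2\pi)^{d/2}e^{(|q|^2-|k|^2)/2}\cos(k\cdot q)$. It is negative only if
$|k|\geq\pi/(2|q|)$, so \eqref{A2} holds, and likewise for any other
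Gaussian. Multiplication of $\Phi$ by a smooth positive definite
function $\Psi\geq0$ convolves the integral with a finite positive
measure. Hence all non-zero products $\Psi(x)e^{-s|x|^2}$, $s>0$,
satisfy our assumptions, and these include functions of compact
support.

Note that, for the Gaussian, $1-e^{-\phi}$ is never positive definite.
Indeed, it is entire and bounded for purely imaginary arguments, which
is impossible for a non-constant characteristic function.

For a measure $\theta$ we write
\[
\phi\theta(x)=\int\phi(x-y)\,\theta(dy),\qquad
\|\theta\|_\phi^2=\langle\phi\theta,\theta\rangle .
\]
The energy of a finite configuration is
\[
H(\eta)=\sum_{\{x,y\}\subset\eta}\phi(x-y)
=\tfrac12\|\eta\|_\phi^2-\tfrac12\phi(0)|\eta|.
\]
A non-negative measure $\omega$ on $\R^d$ will be called a
\emph{source}. For bounded $\Lambda$ it defines the probability measure
\[
\mu_\Lambda^\omega(d\eta)=Z_\Lambda(\omega)^{-1}
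e^{-H(\eta)-\langle\phi\omega,\eta\rangle}\lambda_z(d\eta),
\qquad\eta\in\Gamma_\Lambda .
\]
A probability measure $\nu$ on $\Gamma$ is a \emph{Gibbs measure} if,
for every bounded $\Lambda$, the conditional law of $\gamma_\Lambda$
given $\omega=\gamma_{\Lambda^c}$ is $\mu_\Lambda^\omega$. Since
$\phi\geq0$ and $C_\phi<\infty$, Gibbs measures exist for all $z>0$;
see \cite[Appendix B]{Ja}.

The generator of the Glauber dynamics acts on cylinder functions by
\[
LF(\gamma)=\sum_{x\in\gamma}\bigl[F(\gamma\setminus x)-F(\gamma)\bigr]
+z\int e^{-\phi\gamma(x)}\bigl[F(\gamma\cup x)-F(\gamma)\bigr]dx .
\]
It is symmetric in $L^2(\nu)$ for every Gibbs measure $\nu$, with the
Dirichlet form \cite{KL}
\[
\mathcal E(F)=-\int FLF\,d\nu=\int\sum_{x\in\gamma}
\bigl(F(\gamma\setminus x)-F(\gamma)\bigr)^2\,\nu(d\gamma).
\]
We denote its Friedrichs extension again by $L$.

It is convenient to replace $z$ by the \emph{mean-field density}
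$\rho$, defined by
\begin{equation}\label{rho}
\zeta:=ze^{\phi(0)/2}=\rho\exp\Bigl(\rho\int\phi\,dx\Bigr).
\end{equation}
For fixed $\beta$, the map $z\mapsto\rho$ is an increasing bijection of
$(0,\infty)$. Below, $C$ and $c$ are positive constants which depend
only on $d$ and $\Phi$.

\begin{lemma}\label{mass}
Let $\rho\geq1$. For all $\Lambda$, $\omega$ and every unit cube $Q$,
\[
\int|\eta_Q|^2\,\mu_\Lambda^\omega(d\eta)\leq C\rho^2 .
\]
The same bound holds for every Gibbs measure.
\end{lemma}
\begin{proof}
It suffices to consider cubes $Q$ of a fixed side, at most one, so
small that $\Phi(x-y)\geq\Phi(0)/2$ for $x,y\in Q$. Given the
configuration outside $Q$, the probabilities $p_k$ of finding $k$
points in $Q$ satisfy
\[
p_{k+1}\leq p_k\,\frac{z\,e^{-k\phi(0)/2}}{k+1}.
\]
The ratio $\int\phi\,dx/\phi(0)$ does not depend on $\beta$. Hence
\eqref{rho} gives $p_{k+1}\leq p_k/2$ for $k\geq C\rho$.
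\end{proof}

\begin{lemma}\label{localgap}
For all $\Lambda$, $\omega$ and bounded $F$,
\[
\Var_{\mu_\Lambda^\omega}F\leq e^{z|\Lambda|}\int\sum_{x\in\eta}
\bigl(F(\eta\setminus x)-F(\eta)\bigr)^2\mu_\Lambda^\omega(d\eta).
\]
\end{lemma}
\begin{proof}
Let $w$ be the density of $\mu_\Lambda^\omega$ with respect to
$\lambda_z$. It does not increase when points are added. Put
$g_k=(F(x_1,\ldots,x_k)-F(x_1,\ldots,x_{k-1}))^2$. Then
$(F(x_1,\ldots,x_m)-F(\emptyset))^2\leq m\sum_{k\leq m}g_k$, and the
variance is at most
\[
\sum_{k\geq1}\sum_{m\geq k}\frac{m\,z^m|\Lambda|^{m-k}}{m!}
\int_{\Lambda^k}g_k\,w(x_1,\ldots,x_k)\,dx .
\]
It remains to use $m/m!\leq k/(k!\,(m-k)!)$.
\end{proof}

\section{Contraction and ergodicity at high density}

\subsection{Description of the mean-field approximation}

We set
\[
\kappa=\frac1{2d+2},\qquad b=\frac\kappa5,\qquad\ell=\lceil\rho^a\rceil .
\]
The letter $K$ denotes exponents which depend only on $d$. The number
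$a=a(d)>0$ is chosen so small that the finitely many powers $\ell^K$
which occur below are at most $\rho^{b/4}$ for large $\rho$. From now
on we assume that $\beta\leq\rho^a$ and that $\rho$ is large. The
symbol $o(1)$ refers to $\rho\to\infty$, uniformly in $\beta$ and in
all other data.

Partition $\R^d$ into the cubes $\ell^2(i+[0,1)^d)$, $i\in\Z^d$, called
\emph{cells}. A \emph{region} is a union of cells contained in some
cube of side $5\ell^3$. If $\Delta$ is a union of cells, then
$\Delta^+$ is the union of all cells which touch $\Delta$, including
those of $\Delta$. The size of a source, as seen from a region $U$, is
\[
[\omega]_U=\int e^{-\dist(y,U)/2}\,\omega(dy).
\]

Let $[\omega]_U<\infty$. On non-negative densities $m$ on $U$ consider
the strictly convex functional
\[
\int_Um\Bigl(\log\frac m\zeta-1\Bigr)dx+\langle\phi\omega,m\rangle
+\tfrac12\|m\|_\phi^2 .
\]
By the direct method it has a minimizer $n=n_U^\omega$. This is the
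unique solution of
\begin{equation}\label{MF}
n=\zeta\exp(-\phi\omega-\phi n)\quad\text{on }U,\qquad
n=0\quad\text{off }U .
\end{equation}
We denote the minimum by $-p_U(\omega)$. By \eqref{MF},
$p_U(\omega)=\int n\,dx+\frac12\|n\|_\phi^2$. Uniqueness and
\eqref{rho} imply that, on $U$,
\begin{equation}\label{consist}
n_U^{\rho1_{U^c}}=\rho,\qquad
n_U^{\omega+n1_{\Lambda\setminus U}}=n
\quad\text{if }U\subset\Lambda\text{ and }n=n_\Lambda^\omega .
\end{equation}
For a density $n$ on $U$ we put
\[
\Xi(n)=\int e^{-\frac12\|\eta-n\|_\phi^2}\,\pi_n(d\eta)\in(0,1].
\]

\begin{proposition}\label{repr}
Let $n=n_U^\omega$. Then $\int_Qn\,dx\leq C\rho$ for every unit cube
$Q$, and
\begin{equation}\label{centered}
\mu_U^\omega(d\eta)=\Xi(n)^{-1}e^{-\frac12\|\eta-n\|_\phi^2}\pi_n(d\eta),
\qquad Z_U(\omega)=e^{p_U(\omega)}\,\Xi(n).
\end{equation}
\end{proposition}
\begin{proof}
For a small cube $Q$ as in the proof of Lemma~\ref{mass}, the number
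$t=\int_Qn\,dx$ satisfies $t\leq\zeta e^{-t\phi(0)/2}$. By \eqref{rho},
$t\leq C\rho$. Next, by \eqref{MF},
\[
\lambda_\zeta(d\eta)=\exp\Bigl(\int n\,dx
+\langle\phi\omega+\phi n,\eta\rangle\Bigr)\pi_n(d\eta).
\]
Also $e^{-H(\eta)}\lambda_z(d\eta)
=e^{-\frac12\|\eta\|_\phi^2}\lambda_\zeta(d\eta)$. Completing the
square gives \eqref{centered}.
\end{proof}

The next statement is the only place where \eqref{A2} is used with
$q\neq0$. Notice that the sources may be very far from equilibrium.

\begin{proposition}\label{decay}
Let $[\omega]_U,[\omega']_U\leq\rho^4$, and let $\omega$ and $\omega'$
coincide outside a set $\Delta$. Then, for $x\in U$, we have
$n_U^\omega(x)\leq\rho^K$ and
\begin{align}
|\phi\omega(x)-\phi\omega'(x)|&\leq\rho^5e^{-\dist(x,\Delta)/2},
\label{field}\\
|\log n_U^\omega(x)-\log n_U^{\omega'}(x)|
&\leq\rho^Ke^{-\dist(x,\Delta)/\ell}.\label{screen}
\end{align}
\end{proposition}
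\begin{proof}
Write $n,n'$ for the two solutions, and let $f=\phi\omega-\phi\omega'$.
The bound \eqref{field} follows from \eqref{A1}. By \eqref{A1},
\eqref{MF} and Proposition~\ref{repr}, $|\nabla\log n|\leq\rho^5$ on
each cell of $U$. Thus $n\geq c\,n(x)$ on a cube of side $\rho^{-5}$
which contains $x$. Since $n$ has mass at most $C\rho$ in this cube, we
get $n\leq S:=\rho^{5d+2}$. The same holds for $n'$.

Let $g=n-n'$, and let $\bar n=g/(\log n-\log n')$ be the logarithmic
mean, with $\bar n=n$ where $n=n'$. It lies between $n$ and $n'$.
Subtracting the equations \eqref{MF}, we obtain
\[
\mathcal Ag=-f,\qquad\text{where }\mathcal Au=u/\bar n+1_U\,\phi u
\text{ acts in }L^2(U).
\]
For real $u$ and $|q|\leq1/\ell$, symmetrization and \eqref{A2} yield
\begin{align*}
\langle u,e^{q\cdot x}\mathcal Ae^{-q\cdot x}u\rangle
&=\int\frac{u^2}{\bar n}\,dx
+\iint u(x)u(y)\phi(x-y)\cosh\bigl(q\cdot(x-y)\bigr)\,dx\,dy\\
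&\geq\bigl(S^{-1}-\beta C_p\ell^{-p}\bigr)\|u\|^2
\geq\frac{\|u\|^2}{2S},
\end{align*}
if $p$ is large enough. Hence
$\|e^{q\cdot x}\mathcal A^{-1}e^{-q\cdot x}\|\leq2S$. Given unit cubes
$Q,Q'\subset U$, take $|q|=1/\ell$, with $q$ pointing from the center
of $Q'$ to that of $Q$. This gives
\[
\|1_Q\mathcal A^{-1}1_{Q'}\|\leq CSe^{-\dist(Q,Q')/\ell}.
\]
Summing over $Q'$ and using \eqref{field}, we find
$\|g\|_{L^2(Q)}\leq\rho^Ke^{-\dist(Q,\Delta)/\ell}$. Now
\eqref{screen} follows from $\log n-\log n'=-f-\phi g$ and \eqref{A1}.
\end{proof}

\subsection{Estimates in a finite volume}

We call a density $n$ \emph{$j$-flat} on $U$ if
$|\log(n/\rho)|\leq j\rho^{-b}$ on $U$. Flatness survives conditioning
on a typical configuration.

\begin{proposition}\label{stab}
Let $U\subset\Lambda$ be regions, and let $n=n_\Lambda^\omega$ be
$j$-flat on $U$, $j\leq5$. Then, with $\mu_\Lambda^\omega$-probability
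$1-o(1)$, the configuration $\sigma=\eta_{\Lambda\setminus U}$ has at
most $\rho^2$ points and $n_U^{\omega+\sigma}$ is $(j+1)$-flat on $U$.
\end{proposition}
\begin{proof}
The bound on $|\sigma|$ follows from Lemma~\ref{mass} and Markov's
inequality. We next show that
\begin{equation}\label{lower}
\Xi(n)\geq\exp\bigl(-\ell^K\rho^{1-2\kappa}\bigr).
\end{equation}
Divide $\Lambda$ into cubes $Q$ of side $s=1/\lceil\rho^\kappa\rceil$,
and put $t_Q=\int_Qn\,dx$. A Poisson variable of mean $t$ equals
$\lfloor t\rfloor$ with probability at least $c(1+t)^{-1/2}$. Thus the
event that every $Q$ contains exactly $\lfloor t_Q\rfloor$ points has
$\pi_n$-probability at least $\exp(-\ell^Ks^{-d})$.

On this event the points are independent, with the laws $n1_Q/t_Q$. The
conditional mean of $\eta-n$ has total variation at most one in each
cube. Each point contributes at most $C\beta s^2$ to the variance of
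$\eta$ in the seminorm $\|\cdot\|_\phi$, because $\nabla\phi(0)=0$.
Therefore the conditional mean of $\|\eta-n\|_\phi^2$ is at most
\[
\ell^K(s^{-2d}+\rho s^2)\leq\ell^K\rho^{1-2\kappa}.
\]
Jensen's inequality gives \eqref{lower}.

Now let $m=n_U^{\omega+\sigma}$ and $v=\phi(m+\sigma-n)$. By
\eqref{MF}, $m=ne^{-v}$ on $U$. Put
\[
G(\sigma)=\int_U\Bigl(m\log\frac mn-m+n\Bigr)dx
+\tfrac12\|m+\sigma-n\|_\phi^2 .
\]
In \eqref{centered} we integrate over $\eta_U$, after changing the
intensity on $U$ from $n$ to $m$. The density of this change is
$\exp(\langle v,\eta_U\rangle+\int_U(m-n)\,dx)$. Its first term cancels
the part of $\frac12\|(\eta_U-m)+(m+\sigma-n)\|_\phi^2$ which is linear
in $\eta_U-m$. We find that $\sigma$ has the density
\[
e^{-G(\sigma)}\,\Xi(m)/\Xi(n)
\]
with respect to $\pi_{n1_{\Lambda\setminus U}}$. Since $\Xi(m)\leq1$,
it follows from \eqref{lower} that $G(\sigma)\leq\rho^{1-\kappa}$ with
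probability $1-o(1)$.

Fix such a $\sigma$. As $n\geq\rho/2$ on $U$, the first term of $G$
gives
\begin{equation}\label{L2}
\int_U\min(v^2,1)\,dx\leq C\rho^{-\kappa}.
\end{equation}
The second term and the Cauchy--Schwarz inequality in Fourier space
give
\[
|\partial^\alpha v|\leq|\partial^{2\alpha}\phi(0)|^{1/2}
\|m+\sigma-n\|_\phi\leq C_\alpha\rho^{1/2}.
\]
Divide $U$ into cubes of side $1/\lceil\rho^{\kappa/(4d)}\rceil$. By
\eqref{L2}, $|v|\leq\rho^{-\kappa/4}$ on at least half of each cube. On
each cube, $v$ differs by at most $\rho^{-\kappa/4}$ from its Taylor
polynomial of a sufficiently large degree depending only on $d$. A
polynomial of fixed degree which is bounded by $t$ on half of a cube is
bounded by $Ct$ on the whole cube (the Remez inequality). Hence
$|v|\leq C\rho^{-\kappa/4}\leq\rho^{-b}$ on $U$.
\end{proof}

For flat densities, $\Xi$ can be computed up to a factor $1+o(1)$.

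\begin{proposition}\label{gauss}
For every region $U$ there is a number $\Xi_U>0$ such that
$\Xi(n)=(1+o(1))\,\Xi_U$ for all $6$-flat densities $n$ on $U$.
\end{proposition}
\begin{proof}
Let $\psi$ be the smooth centered Gaussian field with covariance
$\phi(x-y)$. Since $\E e^{i\langle\psi,\theta\rangle}
=e^{-\frac12\|\theta\|_\phi^2}$, we have
\begin{equation}\label{SG}
\Xi(n)=\E\exp\int_Un\,(e^{i\psi}-1-i\psi)\,dx .
\end{equation}
Let $\phi_U$ be the operator of convolution with $\phi$, restricted to
$L^2(U)$. Then $0\leq\phi_U\leq C\ell$. We set
\[
\Xi_U=\E\exp\Bigl(-\frac\rho2\int_U\psi^2dx\Bigr)
=\det(1+\rho\phi_U)^{-1/2}.
\]
Approximate $\psi$ by its Taylor polynomials of degree less than $p$ on
cubes of side $1/\ell$. The mean square error in $L^2(U)$ is at most
$C_p\beta|U|\ell^{-2p}$, which is below $1/\rho$ for a suitable $p$.
The approximations lie in a space of dimension $C|U|\ell^d$. Hence the
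eigenvalues of $\phi_U$, apart from the largest $C|U|\ell^d$ of them,
have sum at most $1/\rho$. Consequently
\begin{equation}\label{det}
\Xi_U\geq e^{-\ell^K}.
\end{equation}

Put $\Theta=\rho^{b/2}$, and consider the event
\[
\mathcal G=\Bigl\{\sup_U|\nabla\psi|\leq\Theta,\quad
\rho\int_U(1-\cos\psi)\,dx\leq\Theta\Bigr\}.
\]
By Fernique's theorem on unit cubes, the first condition fails with
probability at most $C|U|e^{-c\Theta^2/\beta}\leq e^{-\Theta}$. If the
second one fails, the integrands of both $\Xi(n)$ and $\Xi_U$ have
modulus at most $e^{-\Theta/2}$. They always have modulus at most one.
By \eqref{det}, the complement of $\mathcal G$ therefore contributes
$o(1)\,\Xi_U$ to both expectations.

Assume that $\mathcal G$ occurs and that $\psi(x)$ is at distance $t$
from $2\pi\Z$ for some $x\in U$. Then this distance is at least $t/2$
on a cube of side $ct/\Theta$ in $U$. So
$c\rho t^2(t/\Theta)^d\leq\Theta$, that is,
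\[
t\leq t_0:=C(\Theta^{d+1}/\rho)^{1/(d+2)}.
\]
Note that $t_0\Theta=o(1)$. By continuity, $\psi=2\pi k+\chi$ on $U$,
where $|\chi|\leq t_0$ and $k$ is an integer valued function which is
constant on each cell. We also have $\rho\int_U\chi^2dx\leq3\Theta$.
As $n$ is $6$-flat and $\Theta\rho^{-b}=o(1)$,
\[
\int_Un(1-\cos\psi)\,dx=\frac\rho2\int_U\chi^2dx+o(1).
\]
If $k=0$, then in addition
$|\int_Un(\sin\psi-\psi)\,dx|\leq Ct_0\Theta=o(1)$. Thus on
$\mathcal G\cap\{k=0\}$ the two integrands agree up to a factor
$1+o(1)$.

On $\mathcal G\cap\{k\neq0\}$ the integrand of $\Xi_U$ is at most
$e^{-\Theta}$. The contribution of a given $k\neq0$ to \eqref{SG} has
modulus at most
\begin{align*}
2\,\E\exp\Bigl(-\frac\rho2\int_U(\psi-2\pi k)^2dx\Bigr)
&=2\,\Xi_U\exp\bigl(-2\pi^2\langle k,(\rho^{-1}+\phi_U)^{-1}k\rangle\bigr)\\
&\leq2\,\Xi_U\exp\Bigl(-c\,\ell^{2d-1}\sum_{\text{cells}}k^2\Bigr).
\end{align*}
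There are at most $(5\ell)^d$ cells, so the sum over all $k\neq0$ is
$o(1)\,\Xi_U$.
\end{proof}

We can now compare two boundary conditions, first when both are flat.

\begin{proposition}\label{twoflat}
Let the region $\Lambda$ be the disjoint union of regions $U$ and $V$.
Let $[\omega]_\Lambda,[\omega']_\Lambda\leq2\rho^3$, and let $\omega$
and $\omega'$ coincide outside a set $\Delta$ with
$\dist(V,\Delta)\geq\ell^2$. If $n_\Lambda^\omega$ and
$n_\Lambda^{\omega'}$ are $4$-flat on $\Lambda$, then
$\|\mu_\Lambda^\omega-\mu_\Lambda^{\omega'}\|_V=o(1)$.
\end{proposition}
\begin{proof}
Let $\mathcal T$ be the set of $\sigma\in\Gamma_V$ such that
$|\sigma|\leq\rho^2$ and both $n_U^{\omega+\sigma}$ and
$n_U^{\omega'+\sigma}$ are $6$-flat on $U$. We claim that $\mathcal T$
has probability $1-o(1)$ under both marginals. By symmetry and
Proposition~\ref{stab}, it suffices to check that
$\sigma\in\mathcal T$ whenever $|\sigma|\leq\rho^2$ and
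$n_U^{\omega+\sigma}$ is $5$-flat.

Let $x\in U$. If $\dist(x,\Delta)\geq\ell^2/2$, apply \eqref{screen} to
the sources $\omega'+\sigma$ and $\omega+\sigma$. Otherwise
$\dist(x,V)\geq\ell^2/2$, and we apply it to $\omega'+\sigma$ and
$\omega'+n_\Lambda^{\omega'}1_V$. By \eqref{consist}, the solution for
the last source is $4$-flat. In both cases the error is
$\rho^Ke^{-\ell/2}\leq\rho^{-b}$, and the claim follows.

Put $f=\phi\omega'-\phi\omega$ and $\omega_s=(1-s)\omega+s\omega'$. The
function $s\mapsto p_U(\omega_s+\sigma)$ is a maximum of affine
functions, and $-\langle f,n_U^{\omega_s+\sigma}\rangle$ is a
subgradient of it. By \eqref{centered}, the density of the second
marginal with respect to the first is a constant times
\begin{gather*}
e^{-\langle f,\sigma\rangle}
\frac{Z_U(\omega'+\sigma)}{Z_U(\omega+\sigma)}
=e^{-D(\sigma)}\,
\frac{\Xi(n_U^{\omega'+\sigma})}{\Xi(n_U^{\omega+\sigma})},\\
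D(\sigma)=\langle f,\sigma\rangle
+\int_0^1\langle f,n_U^{\omega_s+\sigma}\rangle\,ds .
\end{gather*}
For $\sigma\in\mathcal T$ the ratio of the factors $\Xi$ is $1+o(1)$,
by Proposition~\ref{gauss}. Moreover, \eqref{field} gives
$|\langle f,\sigma\rangle|\leq\rho^7e^{-\ell^2/2}$. For $x\in U$,
Proposition~\ref{decay} gives
\[
|f(x)|\,\bigl|n_U^{\omega_s+\sigma}(x)-n_U^{\omega_s}(x)\bigr|
\leq\rho^Ke^{-\dist(x,\Delta)/2-\dist(x,V)/\ell}\leq\rho^Ke^{-\ell}.
\]
Hence $D(\sigma)=D(\emptyset)+o(1)$. So the two marginals are
proportional on $\mathcal T$ up to a factor $1+o(1)$. Both give mass
$1-o(1)$ to $\mathcal T$, and the assertion follows.
\end{proof}

In fact it is enough that one of the boundary conditions is flat.

\begin{proposition}\label{oneflat}
Let $\Lambda$ be a region and $\Delta$ a union of cells. Let
$[\omega]_\Lambda,[\omega']_\Lambda\leq\rho^3$, and let $\omega$ and
$\omega'$ coincide outside $\Delta$. If $n_\Lambda^{\omega'}$ is
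$2$-flat on $\Lambda$, then
\[
\|\mu_\Lambda^\omega-\mu_\Lambda^{\omega'}\|_{\Lambda\setminus\Delta^{++}}
=o(1).
\]
\end{proposition}
\begin{proof}
Put $\Lambda'=\Lambda\setminus\Delta^+$ and
$V=\Lambda\setminus\Delta^{++}$. By \eqref{screen}, both
$n_\Lambda^\omega$ and $n_\Lambda^{\omega'}$ are $3$-flat on
$\Lambda'$. Let $\sigma$ and $\sigma'$ be the parts in
$\Lambda\cap\Delta^+$ of independent samples from $\mu_\Lambda^\omega$
and $\mu_\Lambda^{\omega'}$. Given these, the laws on $\Lambda'$ are
$\mu_{\Lambda'}^{\omega+\sigma}$ and
$\mu_{\Lambda'}^{\omega'+\sigma'}$.

The sources $\omega+\sigma$ and $\omega'+\sigma'$ coincide outside
$\Delta^+$, and $\dist(V,\Delta^+)\geq\ell^2$. By
Proposition~\ref{stab}, with probability $1-o(1)$ they satisfy the
remaining hypotheses of Proposition~\ref{twoflat} in the region
$\Lambda'$. Averaging over $\sigma$ and $\sigma'$ completes the proof.
\end{proof}

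\subsection{Construction of the contraction}

For $j\in\Z^d$ let $|j|$ be the maximum norm. We introduce the
\emph{boxes} and \emph{blocks}
\[
B_j=\ell^3\bigl(j+[0,1)^d\bigr),\qquad
\Lambda_i=\bigcup_{|j-i|\leq1}B_j .
\]
The \emph{color} of $\Lambda_i$ is the class of $i$ modulo $5\Z^d$.
Blocks of the same color are separated by at least two layers of boxes.
The \emph{update} of $\Lambda_i$ is the Markov operator
\[
E_iF(\gamma)=\int F(\gamma_{\Lambda_i^c}\cup\eta)\,
\mu_{\Lambda_i}^{\gamma_{\Lambda_i^c}}(d\eta).
\]
For an integer $R\geq20$, list the indices with $|i|\leq R$, color by
color, as $i_1,\ldots,i_m$. We define
\begin{equation}\label{round}
A_R=E_{i_1}\cdots E_{i_m}E_{i_m}\cdots E_{i_1}.
\end{equation}
One step of this chain will be called a \emph{round}. It consists of a
forward and a backward \emph{sweep}.

Put $M=\lceil\rho^2\rceil$, and let
\[
\Omega_R=\bigl\{\gamma\in\Gamma:\ |\gamma_{B_j}|\leq Me^{|j|/4}
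\text{ whenever }|j|>R+1\bigr\}.
\]
This set is invariant under the updates. By Lemma~\ref{mass},
\begin{equation}\label{Omega}
\nu(\Gamma\setminus\Omega_R)\leq Ce^{-R/8}
\end{equation}
for every Gibbs measure $\nu$. The difference of two configurations is
measured by the integers
\[
d_j(\gamma,\gamma')=\bigl\lceil|(\gamma\triangle\gamma')_{B_j}|/M\bigr\rceil .
\]

We couple three copies $\gamma,\gamma',\gamma^*$ of the chain. The
first two start from given points of $\Omega_R$. The third starts from
a Gibbs measure, and so has this law at all times. A cell is called
\emph{marked} if the three copies do not all coincide in it. To update
$\Lambda_i$, let $\Delta$ be the union of the marked cells outside
$\Lambda_i$, and let $V=\Lambda_i\setminus\Delta^{++}$. The new
configurations of $\gamma$ and $\gamma'$ in $\Lambda_i$ are coupled as
in Lemma~\ref{coupling}. Given these, the new configuration of
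$\gamma^*$ is sampled so that its part in $V$ is maximally coupled with
that of $\gamma$. Each copy then evolves according to the kernels
$E_i$.

\begin{proposition}\label{growth}
There is $C_0=C_0(d)\geq1$ with the following property. If positive
weights satisfy $u_j\leq e^{|j-j'|}u_{j'}$ for all $j,j'$, then one
round increases $\sum_ju_j\,\E d_j(\gamma,\gamma')$ at most by the
factor $C_0$.
\end{proposition}
\begin{proof}
Consider an update of $\Lambda_i$, given the past, and let $\omega$ and
$\omega'$ be the boundary conditions of the first two copies. The
measure $\mu_{\Lambda_i}^\omega$ arises from
$\mu_{\Lambda_i}^{\omega\cap\omega'}$ by multiplication with
$e^{-\langle\phi(\omega\setminus\omega'),\eta\rangle}\leq1$ and
normalization. Their distance is thus at most the mean of
$\langle\phi(\omega\setminus\omega'),\eta\rangle$ under the latter
measure. The same applies to $\omega'$. By Lemma~\ref{mass} and
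\eqref{A1}, the probability $t$ that the new configurations differ
satisfies
\[
t\leq\min\Bigl\{1,\ \rho^4\sum_{|j'-i|\geq2}d_{j'}\,
e^{-\dist(B_{j'},\Lambda_i)}\Bigr\}.
\]
By Lemma~\ref{mass}, the new number of points in a box
$B_j\subset\Lambda_i$ has $L^2$-norm at most $M/2$. So the new value of
$d_j$ has mean at most $2\sqrt t$. The $d_{j'}$ are integers, and
$\dist(B_{j'},\Lambda_i)\geq\ell^3|j'-i|/3$ for $|j'-i|\geq3$.
Therefore this mean is at most
\begin{equation}\label{onestep}
2\sum_{|j'-i|=2}d_{j'}+2\sum_{|j'-i|\geq3}e^{-\ell|j'-i|}d_{j'} .
\end{equation}

Now consider the consecutive updates of one color. Let $W$ be the
weighted sum before them. Let $X<\infty$ be the weighted sum after
them, taken over the updated boxes only. A box with $|j'-i|=2$ lies in
no block of this color. Hence \eqref{onestep} gives
$X\leq C_1W+\frac12X$ for large $\rho$, with $C_1=C_1(d)$. The whole
sum thus grows at most by the factor $1+2C_1$. A round consists of
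$2\cdot5^d$ such stages.
\end{proof}

\begin{proposition}\label{coal}
Let $|j|\leq R/2$. After one round, $\E d_j(\gamma,\gamma')=o(1)$,
uniformly in $R$, $j$ and the initial points in $\Omega_R$.
\end{proposition}
\begin{proof}
Call an update \emph{successful} if it leaves no marked cell in its set
$V$. We show first that, in the backward sweep, the update of a block
$\Lambda=\Lambda_i$ with $|i-j|\leq2$ is successful with probability
$1-o(1)$.

At that moment every box $B_{j'}$ with $|j'|\leq R+1$ has been updated
at least once. By Lemma~\ref{mass}, its mean number of points is at
most $C\rho\ell^{3d}$ in each copy. Every other box is at distance at
least $\ell^3|j'|/3$ from $\Lambda$. By the definition of $\Omega_R$,
such boxes contribute at most one to $[\gamma]_\Lambda$ and
$[\gamma']_\Lambda$. So these two numbers are at most $\rho^3$ with
probability $1-o(1)$.

Let $\tilde\Lambda$ be the cube of side $5\ell^3$ concentric with
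$\Lambda$. Since $\gamma^*$ is Gibbs distributed, with probability
$1-o(1)$ we also have $[\gamma^*]_{\tilde\Lambda}\leq\rho^3$. Compare
the source $\gamma^*_{\tilde\Lambda^c}$ with
$\rho1_{\tilde\Lambda^c}$. By \eqref{consist} and \eqref{screen}, the
solution of \eqref{MF} in $\tilde\Lambda$ is then $1$-flat on
$\Lambda$. The Gibbs property and Proposition~\ref{stab} now show that
the solution in $\Lambda$ with source $\gamma^*_{\Lambda^c}$ is
$2$-flat with probability $1-o(1)$.

On these events we apply Proposition~\ref{oneflat} twice, with the
boundary condition of $\gamma^*$ as the flat one. The three laws on $V$
are within $o(1)$ of each other, so the update is successful with
conditional probability $1-o(1)$. This proves our first assertion.

Suppose that all $5^d$ of these updates are successful, and that $B_j$
contains a marked cell at the end. We trace it back through the colors
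of the backward sweep. Let the current cell be marked after the updates
of some color. If it lies in no block of this color, it was already
marked before them. If it lies in a successfully updated block, then it
is within two cells of a marked cell outside that block, and we pass to
this cell. The latter belongs to no block of this color, so it was
marked before the updates of this color began.

In this way we move by at most $2\cdot5^d<\ell/2$ cells in all. A box
has $\ell$ cells along each side. Hence we stay in $\Lambda_j$, more
than two cells away from its complement, and we meet only blocks with
$|i-j|\leq2$. When we reach the color of $\Lambda_j$, there is no cell
to pass to. This is a contradiction.

Thus $\gamma$ and $\gamma'$ differ in $B_j$ with probability $t=o(1)$.
As in the previous proof, $\E d_j\leq2\sqrt t$.
\end{proof}

\subsection{Uniqueness and spectral gap}

We are now ready to prove the main result.

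\begin{theorem}\label{main}
Let $\Phi$ satisfy \eqref{A1} and \eqref{A2}. There exist $a=a(d)>0$
and $\rho_0=\rho_0(d,\Phi)\geq1$ with the following property. Suppose
that the density $\rho$ defined by \eqref{rho} satisfies
\[
\rho\geq\rho_0,\qquad\beta\leq\rho^a .
\]
Then the following statements hold.
\begin{enumerate}
\item There is exactly one Gibbs measure $\nu$.
\item There is $\tau>0$ such that, for every cylinder function $F$ and
all $r>0$,
\[
|\Cov_\nu(F,G)|\leq C_F\,e^{-\tau r}\sup|G|
\]
for all bounded measurable $G$ which depend only on the points outside
the ball of radius $r$ about the origin.
\item There is $g>0$ such that $\mathcal E(F)\geq g\Var_\nu F$ for all
cylinder functions $F$. Consequently, for all $F\in L^2(\nu)$ and
$t\geq0$,
\[
\Bigl\|e^{tL}F-\int F\,d\nu\Bigr\|_{L^2(\nu)}
\leq e^{-gt}\|F\|_{L^2(\nu)} .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Call $\gamma,\gamma'\in\Omega_R$ \emph{neighbors at $y\in\Z^d$} if
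$d_y=1$ and $d_j=0$ for $j\neq y$. Start the coupling from such a pair,
with $|y|\leq R/4$. By Proposition~\ref{growth}, after one round
\[
\sum_{|j-y|>r_0}e^{|j-y|/2}\,\E d_j\leq C_0e^{-r_0/2}\leq\tfrac14
\]
for a suitable $r_0=r_0(d)$. For $R\geq4r_0$ the remaining terms, whose
number is bounded, are $o(1)$ by Proposition~\ref{coal}. We fix
$\rho_0$ so large that all previous estimates hold and
\begin{equation}\label{contr}
\sum_je^{|j-y|/2}\,\E d_j\leq\tfrac12 .
\end{equation}

For a bounded function $F$ on $\Omega_R$, let $\delta_j(F)$ be the
supremum of $|F(\gamma)-F(\gamma')|$ over neighbors at $j$. Put
\[
\|F\|_{(s)}=\sup_je^{s|j|}\delta_j(F).
\]
Suppose that $\gamma,\gamma'\in\Omega_R$ differ in finitely many boxes.
We pass from one to the other box by box, first removing and then
adding points, at most $M$ at a time. This path stays in $\Omega_R$,
and it shows that
\begin{equation}\label{path}
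|F(\gamma)-F(\gamma')|\leq\sum_j\delta_j(F)\,d_j(\gamma,\gamma').
\end{equation}
Apply \eqref{path} after one round of the coupling started from
neighbors at $y$. Proposition~\ref{growth}, with $u_j=e^{-|j|}$, gives
the first of the inequalities
\[
\|A_RF\|_{(1)}\leq C_0\|F\|_{(1)},\qquad
\|A_RF\|_{(1/2)}\leq\max\bigl\{\tfrac12\|F\|_{(1/2)},\,
e^{-R/8}\|A_RF\|_{(1)}\bigr\}.
\]
The second follows from \eqref{contr} for $|y|\leq R/4$, and from the
definition of the seminorms for $|y|>R/4$. By iteration, for a cylinder
function $F$,
\begin{equation}\label{iter}
\|A_R^kF\|_{(1/2)}\leq C_F\,\varepsilon_{k,R},\qquad
\varepsilon_{k,R}=2^{-k}+C_0^ke^{-R/8}.
\end{equation}
Here and below $C_F$ does not depend on $k$ and $R$.

Proposition~\ref{growth} also gives
\[
|A_R^kF(\gamma)-A_R^kF(\gamma')|\leq C_FC_0^k\sum_je^{-|j|}d_j(\gamma,\gamma')
\]
for all $\gamma,\gamma'\in\Omega_R$, and this series converges. By
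approximation, \eqref{path} therefore holds for $A_R^kF$ and all pairs
in $\Omega_R$. Let $\nu$ and $\nu'$ be Gibbs measures. By
Lemma~\ref{mass}, the mean of $d_j$ under $\nu\otimes\nu'$ is at most
$2$. Together with \eqref{Omega} and \eqref{iter} this yields
\begin{equation}\label{forget}
\iint|A_R^kF(\gamma)-A_R^kF(\gamma')|\,\nu(d\gamma)\,\nu'(d\gamma')
\leq C_F\,\varepsilon_{k,R}.
\end{equation}

Both measures are invariant under $A_R$. Letting $R\to\infty$ and then
$k\to\infty$ in \eqref{forget}, we obtain $\int F\,d\nu=\int F\,d\nu'$.
This proves statement~1.

If $G$ depends only on the boxes with $|j|>R+1$, then
$\Cov_\nu(F,G)=\Cov_\nu(A_R^kF,G)$. Take
$k=\lfloor R/(16\log(2C_0))\rfloor$ in \eqref{forget}. Then
$\varepsilon_{k,R}$ decays exponentially in $R$, which proves
statement~2.

Finally, let $F$ be a cylinder function with mean zero and
$\|F\|_{L^2(\nu)}=1$. The $E_i$ are orthogonal projections in
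$L^2(\nu)$. By \eqref{round}, $A_R$ is a non-negative self-adjoint
operator and
$\langle F,A_RF\rangle=\|E_{i_m}\cdots E_{i_1}F\|^2$. Jensen's
inequality for the spectral measure and \eqref{forget} give
\[
\langle F,A_RF\rangle^k\leq\langle F,A_R^kF\rangle
\leq C_F\,\varepsilon_{k,R}.
\]
Since $k$ is arbitrary,
$\limsup_{R\to\infty}\langle F,A_RF\rangle\leq\frac12$. Each point of
$\R^d$ lies in $3^d$ blocks. Hence Lemmas~\ref{union} and
\ref{localgap} imply
\[
\frac18\leq\sum_{i\in\Z^d}\|F-E_iF\|^2_{L^2(\nu)}
\leq3^de^{z|\Lambda_0|}\,\mathcal E(F).
\]
Cylinder functions form a core of the closed form, so statement~3
follows.
\end{proof}

The constant $g$ obtained in this way is very small, because of the
crude Lemma~\ref{localgap}. We have not tried to optimize it.

\begin{corollary}\label{cor}
Let $\Phi$ satisfy \eqref{A1} and \eqref{A2}; for example, let
$\Phi(x)=e^{-|x|^2/2}$.
\begin{enumerate}
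\item For every $\beta>0$ there is $z_0(\beta)<\infty$ such that all
conclusions of Theorem~\ref{main} hold for all $z\geq z_0(\beta)$.
\item There is $\beta_0>0$ such that, for all $\beta\leq\beta_0$ and
all $z>0$, the Gibbs measure is unique and the Glauber generator has a
spectral gap.
\end{enumerate}
\end{corollary}
\begin{proof}
For the first statement, let $z_0(\beta)$ correspond to
$\rho=\max\{\rho_0,\beta^{1/a}\}$ in \eqref{rho}. For the second, take
$\beta_0\leq1$. Then Theorem~\ref{main} applies whenever
$\rho\geq\rho_0$. If $\rho<\rho_0$, then by \eqref{rho}
\[
zC_\phi\leq\Bigl(\beta\rho_0\int\Phi\,dx\Bigr)
\exp\Bigl(\beta\rho_0\int\Phi\,dx\Bigr)<\frac1e,
\]
provided $\beta_0$ is small enough. For $\phi\geq0$ and $zC_\phi<1/e$
the Gibbs measure is unique \cite{Ru,MP}, and the spectral gap is at
least $1-zC_\phi$ \cite{KL}.
\end{proof}

\end{document}
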